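# Rank is monotone under embeddings of lattice von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Λ and Γ be lattices in semisimple groups H and G over arbitrary local fields. We prove that if LΛ embeds into an amplification of LΓ, with any index, then rk H ≤ rk G. The same holds for group measure space algebras of arbitrary probability measure preserving actions. In particular, L(SL_{n+1}(ℤ)) does not embed into L(SL_n(ℤ)). We deduce that every ICC irreducible lattice in a semisimple Lie group has a prime group factor, and that every free ergodic probability measure preserving action of a lattice in a noncompact simple group gives a prime factor.

## 1. Introduction

A *semisimple group* means a finite product G = ∏ **G**_j(k_j), where **G**_j is a connected semisimple group over a local field k_j of any characteristic. Its rank, rk G, is the sum of the k_j-ranks. Connes' rigidity conjecture for lattices predicts in particular that the von Neumann algebra of a lattice in G determines rk G; see [Ho, §5].

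### Previous results

- Cowling and Haagerup [CH] obtained non-embedding results from approximation properties. The work of Ozawa [Oz], Sako [Sa] and Ding–Peterson [DP] on biexactness excludes embeddings of higher rank lattice factors into rank one lattice factors.
- For lattices in products of rank one groups, see Ozawa–Popa [OP], Popa–Vaes [PV] and Drimbe–Hoff–Ioana [DHI]. The last paper proves primeness for ICC irreducible lattices in such products and records the problem in the presence of a higher rank simple factor as open.
- Boutonnet and Houdayer (see [Ho], [BH]) recover the rank from the *inclusion* of LΓ in its boundary crossed product.
- The strongest result is announced in OpenAI's preprints [OA] of September 2026. They classify the *bifinite* correspondences for group factors of *property (T)* lattices in *characteristic zero*, and deduce W\*-superrigidity for these groups.

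The theorems of [OA] do not cover embeddings of infinite index, crossed products, lattices without property (T), or positive characteristic. We settle the rank problem in all these cases.

### Results

In a tracial crossed product Q ⋊ Γ, let e_F denote the projection of L²(Q ⋊ Γ) onto the closed span of Qu_γ, γ ∈ F.

**Theorem A.** *Let Λ be a lattice in a semisimple group H, and let Γ be a discrete subgroup of a semisimple group G. Let Γ act on an injective tracial von Neumann algebra (Q,τ), preserving τ, and put N = Q ⋊ Γ. If there is a nonzero ∗-homomorphism θ: C\*_r(Λ) → N, then*

$$\operatorname{rk}H\le \operatorname{rk}G .$$

*Suppose that equality holds, and put p = θ(1). Then for every ε > 0 there is a finite set F ⊂ Γ such that ‖u − e_F u‖₂ < ε for all unitaries u of θ(Λ)′ ∩ pNp. In particular, this relative commutant is atomic if Q is finite dimensional.*

Since M_k(Q ⋊ Γ) = M_k(Q) ⋊ Γ, the following is immediate.

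**Corollary B.**

1. *For m, n ≥ 2, L(SL_m(ℤ)) embeds into a matrix algebra over L(SL_n(ℤ)) if and only if m ≤ n.*
2. *Let Λ < H and Γ < G be lattices, with arbitrary probability measure preserving (p.m.p.) actions on Σ and Σ′. If L^∞(Σ) ⋊ Λ embeds into a matrix algebra over L^∞(Σ′) ⋊ Γ, then rk H ≤ rk G. If the two crossed products are isomorphic, the ranks are equal.*
3. *The von Neumann algebra of any lattice in G determines rk G. For example, L(PSL_n(𝔽_q[t])) determines n.*

A II₁ factor is *prime* if it is not a tensor product of two II₁ factors. In the next theorem, S = **S**(k) is noncompact and **S** is almost k-simple.

**Theorem C.**

1. *Let H = S × H″ be semisimple, and let Λ < H be a lattice with Λ ∩ (Z(S) × H″) = {e}. Then LΛ is a prime II₁ factor.*
2. *Let Λ be a lattice in S. Then L^∞(Σ) ⋊ Λ is prime for every free ergodic p.m.p. action of Λ on a standard space Σ.*

Part 1 covers every ICC irreducible lattice in a connected semisimple Lie group with finite center and no compact factors. Indeed, such a lattice embeds as a lattice in the adjoint group, where it projects injectively to each simple factor. Part 2 is the von Neumann algebraic counterpart of Zimmer's indecomposability theorem for orbit equivalence relations [Zi1].

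For isomorphisms between group factors in its class, [OA] is much stronger than Corollary B(3), and it should also yield Theorem C(1) for that class. I claim no novelty for those cases. To my knowledge, Corollary B(1), Corollary B(2) and Theorem C(2) are new already for the groups SL_n(ℤ), n ≥ 3. No result of [OA] is used below.

### Method

Sako [Sa] transfers boundary amenability through a measure coupling. His obstacle is that the transferred unitaries do not have finite propagation. He cuts them by projections so that they do.

We follow this plan for the coupling H/Λ. It gives access to singular tori of H and their centralizers, which need not meet Λ. We show that each torus in a suitable chain forces one more simple root of G to be unbounded on Fourier supports. The main step is Lemma 4.1, a noncommutative version of Sako's cutting argument.

Flag varieties were used as partial boundaries for group factors in [BIP]. Induction, the counting of Cartan gaps, and boundary spectral measures also appear, in the finite index setting, in [OA].

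## 2. Boundary coordinates

We use the following standard structure theory; see [Ma, Ch. I] and [Be].

Let A be the product of the groups of points of maximal split tori of the factors of G. Let Δ be the set of simple roots, so |Δ| = rk G. We write α(a) for log|α(a)|. The homomorphism A → ℝ^Δ is proper and has cocompact image.

There is a compact set Ω with G = ΩA⁺Ω. Fix such a decomposition of each g ∈ G, and let κ_α(g) ≥ 0 be the value of α on its middle term. A subset of G is bounded exactly when all κ_α are bounded on it. For fixed g₁, g₂,

$$\sup_{g}|\kappa_\alpha(g_1gg_2)-\kappa_\alpha(g)|<\infty. \tag{2.1}$$

Fix I ⊂ Δ. Let A_I be the group of points of the subtorus killed by Δ∖I, and let L be its centralizer. Let P = LU and P⁻ = LU⁻ be the associated opposite parabolic subgroups. Both are cocompact. Multiplication U⁻ × L × U → G is a homeomorphism onto a dense open set, the *big cell*.

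For a_i ∈ A_I, write a_i → ∞_I if α(a_i) → ∞ for all α ∈ I. In that case conjugation by a_i contracts U⁻, and conjugation by a_i⁻¹ contracts U, uniformly on compact sets.

Put D = L/A_I, and denote both quotient maps P → D and P⁻ → D by ℓ. Extend each κ_α continuously to βΓ → [0,∞], and set

$$\partial_I=\{\omega\in\beta\Gamma:\ \kappa_\alpha(\omega)=\infty\iff\alpha\in I\}.$$

By (2.1), this Borel set is invariant under left and right translation by Γ.

**Lemma 2.1.** *There are Borel maps b: ∂_I → G/P, b′: ∂_I → G/P⁻ and s: ∂_I → D, and Borel cocycles d: Γ × G/P → D and d′: Γ × G/P⁻ → D, with the following properties.*

1. *Under ω ↦ γωδ⁻¹,*
$$(b,b',s)\longmapsto\big(\gamma b,\ \delta b',\ d(\gamma,b)\,s\,d'(\delta,b')^{-1}\big).$$
2. *For each γ, the maps d(γ,·) and d′(γ,·) have relatively compact range.*
3. *Put Γ_R = {γ : κ_α(γ) ≤ R for all α ∉ I}. Then s has relatively compact range on the intersection of ∂_I with the closure of Γ_R.*
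4. *Let Γ act on Y = G/P × D by γ(b,t) = (γb, d(γ,b)t). There are Borel maps μ_n: Y → Prob(Γ) with ‖γμ_n(y) − μ_n(γy)‖₁ → 0 for all γ and y.*

*Proof.* Let J = {(g,h) ∈ P × P⁻ : ℓ(g) = ℓ(h)}.

*Claim.* If g_i a_i h_i⁻¹ = a_i′, where a_i, a_i′ → ∞_I, g_i → g and h_i → h, then (g,h) ∈ J.

Choose z ∈ G/P such that z and hz both lie in the dense open set U⁻P/P. Taking limits in g_i a_i z = a_i′h_i z gives gP = P. The same argument on G/P⁻, applied to the inverse equation, gives h ∈ P⁻. So eventually h_i = u_i⁻ l_i u_i lies in the big cell, and

$$g_i=(a_i'u_i^-a_i'^{-1})\,(a_i'l_ia_i^{-1})\,(a_iu_ia_i^{-1}).$$

The L-coordinate is continuous on the big cell, which contains g and h. Hence ℓ(g) = lim l_iA_I = ℓ(h). This proves the claim.

By absorbing part of the Cartan component into the left factor, write each γ ∈ Γ as g_γ a_γ h_γ⁻¹ with a_γ ∈ A_I, in such a way that g_γ, h_γ and all the differences α(a_γ) − κ_α(γ) are bounded on each Γ_R. Every ultrafilter ω ∈ ∂_I contains some Γ_R. So the limits g_ω and h_ω exist, and they are continuous in ω on the closure of each Γ_R.

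Fix γ₁, γ₂ ∈ Γ and put γ′ = γ₁γγ₂⁻¹. Then

$$(g_{\gamma'}^{-1}\gamma_1g_\gamma)\,a_\gamma\,(h_{\gamma'}^{-1}\gamma_2h_\gamma)^{-1}=a_{\gamma'}.$$

Let γ → ω. The claim shows that ω ↦ (g_ω,h_ω)J is a (Γ × Γ)-equivariant map from ∂_I to (G × G)/J.

Choose Borel sections σ: G/P → G and σ′: G/P⁻ → G with relatively compact ranges. Define

$$b=g_\omega P,\qquad b'=h_\omega P^-,\qquad s=\ell(\sigma(b)^{-1}g_\omega)\,\ell(\sigma'(b')^{-1}h_\omega)^{-1}.$$

These depend only on (g_ω,h_ω)J. Put d(γ,b) = ℓ(σ(γb)⁻¹γσ(b)), and define d′ in the same way. Properties 1–3 follow.

For property 4, note that Y is the Γ-space G/A_IU, and that A_IU is a closed solvable group. Choose probability measures ν_n on A_IU with ‖rν_n − ν_n‖ → 0 for all r ∈ A_IU. Choose a Borel section σ₀: Y → G and a Borel left Γ-equivariant map φ: G → Γ. Then μ_n(y) = φ_∗(σ₀(y)ν_n) has the required property, because γσ₀(y) ∈ σ₀(γy)A_IU. ∎

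## 3. Induction and depth

Fix the data of Theorem A and put p = θ(1). Let X = H/Λ, with its invariant probability measure. Choose a Borel section ς: X → H and put

$$c(h,x)=\varsigma(hx)^{-1}h\,\varsigma(x)\in\Lambda .$$

Let B = L^∞(X) ⋊ H, **with H regarded as a discrete group**, and let v_h be its canonical unitaries. This is a tracial von Neumann algebra; we never need it to be separable. Put

$$\tilde Q=B\,\bar\otimes\, Q,\qquad M=B\,\bar\otimes\,N=\tilde Q\rtimes\Gamma,\qquad w_h=v_h\,\theta(c(h,\cdot)).$$

By the cocycle identity, w: H → 𝒰(pMp) is a homomorphism. The map h ↦ θ(c(h,·)) is ‖·‖₂-continuous, by continuity of translation in L¹(H).

Let e_{I,R} be the projection e_F on L²(M) for F = {γ : κ_α(γ) > R for all α ∈ I}.

**Definition.** A subgroup 𝒢 ⊂ 𝒰(pMp) *opens* I ⊂ Δ if

$$\inf_R\ \sup_{a\in\mathcal G}\|e_{I,R}\,a\|_2>0 .$$

Every subgroup opens ∅. The *depth* of 𝒢 is the largest cardinality of a set that 𝒢 opens. It is at most rk G.

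The following proposition is proved in Section 4.

**Proposition 3.1.** *Let S ⊂ H be a closed nonamenable subgroup. Let C ⊂ S be a subgroup such that S = (ΩC)^m for some compact Ω ⊂ S and some m. If a subgroup 𝒢 ⊂ 𝒰(pMp) commutes with w(S), then*

$$\operatorname{depth}(\mathcal G\,w(C))>\operatorname{depth}(\mathcal G).$$

**Lemma 3.2.** *Let H′ be a semisimple group, and let S = **S**(k) be a noncompact almost simple factor of H′. There is a nontrivial k-cocharacter χ of **S** such that C = χ(k^×) has the following properties.*

1. *S = (ΩC)^m for some compact Ω ⊂ S and some m.*
2. *C commutes with a semisimple algebraic subgroup H₁ ⊂ H′ of rank rk H′ − 1.*

*Proof.* Choose χ ≠ 0 in a maximal split torus of **S**, orthogonal to all simple roots but one. Let H₁ be given by the derived group of the centralizer of χ.

The relative Weyl group of **S** has representatives in S and acts irreducibly on the real span of the cocharacters. So the conjugates of χ span that space. Hence a product of finitely many S-conjugates of C is cocompact in the maximal split torus of S. The Cartan decomposition of S now gives property 1. ∎

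**Theorem 3.3.** *Let H′ ⊂ H be a semisimple algebraic subgroup. If a subgroup 𝒢 ⊂ 𝒰(pMp) commutes with w(H′), then*

$$\operatorname{depth}(\mathcal G)+\operatorname{rk}H'\le\operatorname{rk}G .$$

*Proof.* We use induction on rk H′. The case of rank zero is trivial. Otherwise take S, C and H₁ from Lemma 3.2. The group S is nonamenable, so 𝒢w(C) has depth at least depth(𝒢) + 1 by Proposition 3.1. It commutes with w(H₁), so the induction hypothesis applies. ∎

*Proof of Theorem A.* Apply Theorem 3.3 with H′ = H and 𝒢 = 1 ⊗ 𝒰(θ(Λ)′ ∩ pNp). This gives rk H ≤ rk G.

If the ranks are equal, then 𝒢 opens no singleton. The sets {γ ∈ Γ : κ_α(γ) ≤ R for all α} are finite, so the approximation statement follows. If Q is finite dimensional, then 𝒢 is ‖·‖₂-precompact, so the relative commutant has no diffuse summand. ∎

## 4. Proof of Proposition 3.1

Suppose that the two depths are equal. We will deduce that S is amenable.

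Let M₀ be the ∗-algebra spanned by Q̃u_γ, γ ∈ Γ. In a ∗-representation π of M₀, call a vector *normal* if its vector functional extends normally to M. We use the following standard facts. The normal vectors form a closed subspace, whose projection lies in the center of π(M₀)″. On this subspace π extends normally to M. We write

$$\bar\pi:M\to\pi(M_0)''$$

for this extension, taken to be zero on the orthogonal complement. Bounded intertwiners preserve normal vectors and intertwine the extensions. We use the same notation for right actions.

### Step 1. A central vector at the boundary

Let I be a set of maximal cardinality opened by 𝒢, and use the notation of Section 2 for this I. Choose a_n ∈ 𝒢 with inf_n ‖e_{I,n}a_n‖₂ > 0. By assumption, 𝒢w(C) opens no set I ∪ {α} with α ∉ I. Hence

$$\varepsilon(R):=\sum_{\alpha\notin I}\ \sup_{a\in\mathcal Gw(C)}\|e_{I\cup\{\alpha\},R}\,a\|_2\longrightarrow0\qquad(R\to\infty). \tag{4.1}$$

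Form the Hilbert space ultrapower of L²(M) along a free ultrafilter on ℕ. The projections e_F define a representation of ℓ^∞(Γ) = C(βΓ) on it. Let E be the associated spectral measure on βΓ. It commutes with the left and right actions of Q̃, and it is covariant for the left and right actions of Γ.

Let ℋ be the space of vectors in the range of E(∂_I) that are normal for the left action of Q̃. It is invariant under E and under the left and right actions of M₀. Call these actions π and ρ. Bounded Borel functions of b, b′ and s act on ℋ through E.

The set Ξ = {ω : κ_α(ω) = ∞ for all α ∈ I} is invariant on both sides, and E(Ξ) is the decreasing limit of the projections e_{I,R}. Put

$$\xi=E(\Xi)(a_n)_n .$$

Then ξ ≠ 0, and ξ is supported on ∂_I by (4.1). For y ∈ M₀, both ‖π(y)ξ‖ and ‖ρ(y)ξ‖ are at most ‖y‖₂. So ξ belongs to ℋ and is normal on both sides. By Kaplansky's density theorem,

$$\bar\pi(y)\xi=E(\Xi)(ya_n)_n,\qquad \bar\rho(y)\xi=E(\Xi)(a_ny)_n\qquad(y\in M).$$

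Since each a_n lies in pMp and commutes with w(S), we get

$$\xi_h:=\bar\pi(w_h)\xi=\bar\rho(w_h)\xi,\qquad \|\xi_h\|=\|\xi\|\qquad(h\in S). \tag{4.2}$$

Call a bounded set 𝒵 ⊂ ℋ *tight* if for every ε > 0 there is a compact K ⊂ D with ‖1_{D∖K}(s)ζ‖ ≤ ε for all ζ ∈ 𝒵. Compact sets are tight. So is any set that lies within ε of a tight set for every ε > 0. By Lemma 2.1(1) and (2), the operators in π(M₀) and ρ(M₀) send tight sets to tight sets.

We record two tight families.

- **{ξ_h : h ∈ C} is tight.** The part of ξ_h outside the closure of Γ_R has norm at most ε(R). Now apply (4.1) and Lemma 2.1(3).
- **{ξ_h : h ∈ Ω} is tight.** The vectors $\bar\pi(\theta(c(h,\cdot)))\xi$, h ∈ Ω, form a compact set, and the unitaries π(v_h) commute with E.

### Step 2. An auxiliary bimodule

Let 𝒦 = ℋ ⊗ L²(D), where D carries left Haar measure and t denotes the variable in D. Let λ_D be the left regular representation. A bounded Borel field of operators on L²(D), indexed by ∂_I, acts on 𝒦: write ℋ as a direct sum of L²-spaces for E, and let the field act pointwise.

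Put π₁ = π ⊗ 1. Define a right action ρ₁ of M₀ by

$$\rho_1(q)=\rho(q)\otimes1\quad(q\in\tilde Q),\qquad \rho_1(u_\delta^*)=(\rho(u_\delta^*)\otimes1)\,\lambda_D(d'(\delta,b')).$$

It is an action by the cocycle identity. It commutes with π₁ because left translations fix b′.

The operator ρ₁(u_δ\*) implements the map (ω,t) ↦ (ωδ⁻¹, d′(δ,b′)t). By Lemma 2.1(1), this map fixes both b and the product st. This gives the following two facts.

**(a)** For bounded Borel functions φ on Y, the operators φ(b,st) commute with ρ₁(M₀) and with π₁(Q̃). They are covariant under π₁(Γ) for the action in Lemma 2.1(4).

**(b)** For η ∈ C_c(D), define V_η: ℋ → 𝒦 by (V_ηζ)(t) = η(st)ζ. Then ‖V_η‖ ≤ ‖η‖₂, and V_η intertwines ρ with ρ₁.

### Step 3. Cutting to finite propagation

**Lemma 4.1.** *Let 𝒳 ⊂ π(M₀)″ and 𝒴 ⊂ ρ(M₀)″ be sets of contractions. If 𝒳ξ and 𝒴ξ are tight, then 𝒴𝒳ξ is tight.*

*Proof.* Let e and f be the projections onto the closed subspaces

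$$\{\zeta:\mathcal X\zeta\text{ is tight}\}\qquad\text{and}\qquad\{\zeta:\mathcal Y\zeta\text{ is tight}\}.$$

Let ℛ be the ∗-algebra generated by ρ(M₀) and the bounded Borel functions of b′. Its elements commute with 𝒳 and preserve tightness. Hence e ∈ ℛ′.

In the same way, f commutes with every operator T such that T and T\* commute with ρ(M₀) and preserve tightness. In particular, f commutes with π(M₀), and so with 𝒳. Since eξ = fξ = ξ,

$$yx\xi=yf\,xe\,\xi\qquad(x\in\mathcal X,\ y\in\mathcal Y). \tag{4.3}$$

For T ∈ ℛ′ and real η, η′ ∈ C_c(D), put

$$T_{\eta',\eta}=V_{\eta'}^*(T\otimes1)V_\eta=\int_D\eta'(st)\,T\,\eta(st)\,dt .$$

This operator has three properties.

- Its norm is at most ‖T‖‖η‖₂‖η′‖₂.
- It commutes with ρ(M₀). This follows from (b), since T ⊗ 1 commutes with ρ₁(M₀).
- For compact K, it maps vectors supported on {s ∈ K} to vectors supported on {s ∈ (supp η′)(supp η)⁻¹K}.

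Its adjoint has the same form. Therefore T_{η′,η} commutes with f, as well as with 𝒴.

Fix ε > 0. Choose a compact K such that ξ₀ = 1_K(s)ξ satisfies ‖ξ − ξ₀‖ ≤ ε. Fix η ≥ 0 in C_c(D) with integral 1. The map t ↦ η(st)ξ₀ is continuous, vanishes outside K₁ = K⁻¹ supp η, and has integral ξ₀.

The vectors eη(st)ξ₀, t ∈ K₁, form a compact subset of the range of e. Hence

$$\{xe\,\eta(st)\xi_0:\ x\in\mathcal X,\ t\in K_1\}$$

is tight. Choose a compact K₂ such that each of these vectors has norm at most ε/|K₁| outside {s ∈ K₂}. Choose η′ ∈ C_c(D) with 0 ≤ η′ ≤ 1 and η′ = 1 on K₂K₁. Then for every x ∈ 𝒳,

$$\|xe\xi_0-(xe)_{\eta',\eta}\xi_0\|\le\int_{K_1}\|(1-\eta'(st))\,xe\,\eta(st)\xi_0\|\,dt\le\varepsilon .$$

Here xe ∈ ℛ′, so the properties above apply. By (4.3), yxξ lies within 2ε of

$$yf\,(xe)_{\eta',\eta}\,\xi_0=(xe)_{\eta',\eta}\,yf\xi_0 .$$

The set 𝒴fξ₀ is tight by the definition of f. The bounds on the norm and propagation of (xe)_{η′,η} do not depend on x. So the vectors on the right form a tight set. Since ε was arbitrary, the lemma follows. ∎

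By (4.2), $\xi_{gh}=\bar\rho(w_h)\bar\pi(w_g)\xi$ for g, h ∈ S. So by Lemma 4.1, the subsets of S on which h ↦ ξ_h has tight range are closed under products. Since S = (ΩC)^m, Step 1 shows that

$$\{\xi_h:h\in S\}\ \text{ is tight}. \tag{4.4}$$

### Step 4. A central vector in 𝒦

By (4.4), there is a compact K with ‖1_K(s)ξ_h‖² ≥ ‖ξ‖²/2 for all h ∈ S. Choose nonnegative ψ, η ∈ C_c(D) such that ψ has integral 1 and η = 1 on K supp ψ. Put

$$U_h=\bar\pi_1(w_h)\,\bar\rho_1(w_h)^*\qquad(h\in S).$$

This is a unitary representation of S on the range of the projection U_e. By (b) and (4.2),

$$\langle U_h(\xi\otimes\psi),V_\eta\xi\rangle=\langle\xi_h\otimes\psi,V_\eta\xi_h\rangle=\int_D\psi(t)\,\langle\xi_h,\eta(st)\xi_h\rangle\,dt\ \ge\ \tfrac12\|\xi\|^2 .$$

So the element of least norm in the closed convex hull of {U_h(ξ ⊗ ψ) : h ∈ S} is nonzero, and it is invariant. After normalizing, we obtain a unit vector ζ₀ with

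$$\bar\pi_1(p)\zeta_0=\bar\rho_1(p)\zeta_0=\zeta_0,\qquad \bar\pi_1(w_h)^*\zeta_0=\bar\rho_1(w_h)^*\zeta_0\quad(h\in S). \tag{4.5}$$

### Step 5. An injective algebra on the left

Let 𝒞 be the von Neumann algebra generated by π₁(Q) and the operators φ(b,st). The representation of Q is normal by the choice of ℋ. So 𝒞 is generated by an injective algebra and an abelian algebra commuting with it. Hence 𝒞 and 𝒞′ are injective.

Let ℐ be generated by 𝒞 and π₁(Γ). By (a), ℐ commutes with π₁(B) and with ρ₁(M₀). We show that ℐ is injective by the averaging argument of Anantharaman-Delaroche [AD].

The unitaries π₁(u_γ) normalize 𝒞. With μ_n as in Lemma 2.1(4), define

$$E_n(T)=\sum_{\gamma\in\Gamma}\mu_n(b,st)(\gamma)\ \pi_1(u_\gamma)T\pi_1(u_\gamma)^*\qquad(T\in\mathcal C').$$

The coefficients are positive, central in 𝒞′, and sum to 1. So E_n: 𝒞′ → 𝒞′ is unital and completely positive, and it fixes ℐ′ pointwise.

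Let T be a self-adjoint contraction and g ∈ Γ. Then π₁(u_g)E_n(T)π₁(u_g)\* − E_n(T) lies between ±r_n(b,st), where r_n(y) = ‖gμ_n(g⁻¹y) − μ_n(y)‖₁. The operators r_n(b,st) tend strongly to 0 by bounded convergence. So any point-ultraweak cluster point of (E_n) is a conditional expectation from 𝒞′ onto ℐ′. Therefore ℐ′ and ℐ are injective.

### Step 6. An invariant measure

Restrict π₁ to the algebraic crossed product of Q by Γ. Let π_N: N → ℐ be the normal extension of this restriction on its normal part. On vectors that are normal for M, it agrees with $\bar\pi_1$.

Put q = π_N(p). By injectivity, π_N∘θ extends to a unital completely positive map

$$\Theta:\mathcal B(\ell^2\Lambda)\to q\mathcal Iq .$$

The algebra C\*_r(Λ) lies in its multiplicative domain.

Let H₀ be a minimal parabolic subgroup of H. The orbit map λ ↦ λH₀ gives a Λ-equivariant unital ∗-homomorphism j: C(H/H₀) → ℓ^∞(Λ). For a bounded, countably valued, measurable function Φ = ∑ 1_{X_i}f_i from X to C(H/H₀), put

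$$\Psi(\Phi)=\sum_i\pi_1(1_{X_i})\,\Theta(j(f_i)).$$

Since π₁ is normal on B and π₁(B) commutes with ℐ, the map Ψ is well defined, positive and contractive, and Ψ(1) = q. Since C(H/H₀) is separable, Ψ extends by uniform approximation to all bounded measurable Φ. Its range commutes with $\bar\rho_1(M)$.

For h ∈ H, put

$$W_h=\pi_1(v_h)\sum_{\lambda\in\Lambda}\pi_1(1_{\{c(h,\cdot)=\lambda\}})\,\pi_N(\theta(\lambda)).$$

Then W_h\* agrees with $\bar\pi_1(w_h)^*$ on normal vectors, and in particular on ζ₀. Moreover W_hΨ(Φ)W_h\* = Ψ(Φ′), where Φ′(hx) = c(h,x)·Φ(x).

For f ∈ C(H/H₀), let Φ_f(x) = ς(x)⁻¹·f. The definition of c gives (Φ_f)′ = Φ_{h·f}. Define a state on C(H/H₀) by m(f) = ⟨Ψ(Φ_f)ζ₀, ζ₀⟩. For h ∈ S, (4.5) gives

$$m(h\cdot f)=\langle\Psi(\Phi_f)\,\bar\rho_1(w_h)^*\zeta_0,\ \bar\rho_1(w_h)^*\zeta_0\rangle=m(f).$$

So S preserves a probability measure on H/H₀. Since H₀ is amenable, every closed subgroup of H with this property is amenable [Zi2, §4.3]. This contradiction proves Proposition 3.1. ∎

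## 5. Proof of Theorem C

We treat both parts together at first. In part 1, put 𝒟 = ℂ. In part 2, put 𝒟 = L^∞(Σ) and H = S. Let ℒ = 𝒟 ⋊ Λ and r = rk H.

Take χ, C and H₁ from Lemma 3.2 for the factor S of H. Fix a = χ(t₀) with |t₀| > 1, and put c_n(x) = c(aⁿ,x).

**Lemma 5.1.** *Under the hypothesis of Theorem C(1), Λ is ICC, and for all y, z ∈ LΛ,*

$$\int_X\tau\big(y\,u_{c_n(x)}\,z\,u_{c_n(x)}^*\big)\,dx\longrightarrow\tau(y)\tau(z). \tag{5.1}$$

*Proof.* Both assertions follow once we show that, for g ≠ e and g′ in Λ, the measure of {x : c_n(x) g c_n(x)⁻¹ = g′} tends to 0. The defining equation of this set is

$$a^n\,\varsigma(x)g\varsigma(x)^{-1}\,a^{-n}=\varsigma(a^nx)\,g'\,\varsigma(a^nx)^{-1}.$$

The distribution of the right side does not depend on n. So it suffices to show that the left side tends to infinity for almost every x.

Diagonalize χ in a faithful representation of **S**. This shows that aⁿza⁻ⁿ → ∞ for every z ∈ S outside a certain proper parabolic k-subgroup. The intersection of all conjugates of that subgroup is central, because **S** is almost k-simple. The S-component g_S of g is not central, by hypothesis. So the elements h ∈ S for which hg_Sh⁻¹ lies in the parabolic subgroup belong to a proper subvariety, which has Haar measure zero. ∎

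Thus ℒ is a II₁ factor in both parts. Suppose that ℒ = ℒ₁ ⊗̄ ℒ₂, with ℒ₁ and ℒ₂ of type II₁. We use a partial flip, as in [IM].

Consider

$$N=\mathcal L\,\bar\otimes\,\mathcal L=(\mathcal D\,\bar\otimes\,\mathcal D)\rtimes(\Lambda\times\Lambda)$$

and its automorphism that exchanges the two copies of ℒ₂. Let θ be the restriction of this automorphism to C\*_r(Λ × Λ). Then θ(λ,e) = ι(u_λ), where ι: ℒ → N is given by ι(y₁y₂) = y₁ ⊗ y₂ for y_i ∈ ℒ_i.

We will prove that, for every g ∈ Λ,

$$\int_X\|e_{\{g\}\times\Lambda}\,\iota(u_{c_n(x)})\|_2^2\,dx\to0,\qquad \int_X\|e_{\Lambda\times\{g\}}\,\iota(u_{c_n(x)})\|_2^2\,dx\to0 . \tag{5.2}$$

**Why (5.2) gives a contradiction.** Apply Section 3 to θ, with both ambient groups equal to H × H. By (5.2), for every finite F ⊂ Λ, the Fourier mass of w_{(aⁿ,e)} on (F × Λ) ∪ (Λ × F) tends to 0. There are only finitely many pairs of roots. So w(C × {e}) opens a set consisting of one simple root from each copy of H, and its depth is at least 2. But it commutes with w(H₁ × H), and H₁ × H has rank 2r − 1. Theorem 3.3 then gives 2r + 1 ≤ 2r.

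By symmetry, it remains to prove the first limit in (5.2).

**Proof of (5.2) in part 1.** Put z = E_{ℒ₁}(u_g). Checking on elementary tensors gives e_{{g}×Λ} ι(y) = u_g ⊗ E_{ℒ₂}(z\*y) for y ∈ ℒ.

We now use Popa's orthogonality argument [Po1]. Take projections p₁, …, p_m ∈ ℒ₁ of trace 1/m with sum 1. They commute with ℒ₂, so E_{ℒ₂}(y) = E_{ℒ₂}(∑ p_i y p_i). Therefore

$$\|E_{\mathcal L_2}(z^*u_\lambda)\|_2^2\le\sum_i\|p_iz^*u_\lambda p_i\|_2^2=\sum_i\tau(zp_iz^*\,u_\lambda p_iu_\lambda^*).$$

Put λ = c_n(x) and integrate over X. By (5.1), the right side converges to ∑ τ(zp_iz\*)/m ≤ 1/m. Since m is arbitrary, the limit follows.

**Proof of (5.2) in part 2.** Consider the semifinite algebra

$$\mathcal P=\langle\mathcal L,e_{\mathcal D}\rangle\,\bar\otimes\,\mathcal L_2\ \cong\ \mathcal D\,\bar\otimes\,\mathcal B(\ell^2\Lambda)\,\bar\otimes\,\mathcal L_2 .$$

It contains ι(ℒ) = ℒ₁ ⊗̄ ℒ₂. Let Π(λ) = Ad ι(u_λ), acting on L²(𝒫). The trace formula for the basic construction gives

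$$\|e_{\{g\}\times\Lambda}\,\iota(u_\lambda)\|_2^2=\big\langle\Pi(\lambda)(e_{\mathcal D}\otimes1),\ u_ge_{\mathcal D}u_g^*\otimes1\big\rangle .$$

So the first integral in (5.2) is a matrix coefficient of Ind_Λ^S Π, evaluated at aⁿ. Suppose that it does not tend to 0.

Let S⁺ be the closed cocompact normal subgroup of S generated by the unipotent radicals of parabolic k-subgroups. The Howe–Moore theorem [HM] says that the coefficients of a unitary representation of S without S⁺-fixed vectors vanish at infinity. So Ind Π has S⁺-fixed vectors, and hence a nonzero finite-dimensional subrepresentation Π₀.

It follows that $\operatorname{Ind}(\Pi\otimes\overline{\Pi_0}|_\Lambda)\cong(\operatorname{Ind}\Pi)\otimes\overline{\Pi_0}$ has a nonzero invariant vector. Hence Π has a nonzero finite-dimensional invariant subspace. For an orthonormal basis (T_i) of that subspace, the positive element ∑ T_iT_i\* of L¹(𝒫) is Λ-invariant. One of its spectral projections is a nonzero projection f ∈ 𝒫 of finite trace that commutes with every ι(u_λ).

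Cut f by a central projection so that it stays nonzero and its center-valued trace is bounded by an integer m. By comparison of projections, there is v ∈ 𝒫 with v\*v = f and p′ := vv\* ∈ 𝒟 ⊗̄ M_m(ℂ) ⊗̄ ℒ₂. Then θ′(y) = vι(y)v\* defines a nonzero ∗-homomorphism

$$\theta':C_r^*(\Lambda)\to\mathcal D\,\bar\otimes\,M_m(\mathbb C)\,\bar\otimes\,\mathcal L_2\ \subset\ \mathcal D\,\bar\otimes\,M_m(\mathbb C)\,\bar\otimes\,\mathcal L=Q\rtimes\Lambda,$$

where Q = 𝒟 ⊗̄ M_m(ℂ) ⊗̄ 𝒟 is injective. The range of θ′ commutes with the copy of ℒ₁ in the last tensor factor. By the equality case of Theorem A, there is a finite F ⊂ Λ with

$$\|e_F(p'u)\|_2\ge\tfrac12\|p'\|_2\qquad\text{for all }u\in\mathcal U(\mathcal L_1). \tag{5.3}$$

On the other hand, no corner of the II₁ factor ℒ₁ embeds into the abelian algebra 𝒟. By Popa's intertwining theorem [Po2, Theorem 2.1 and Corollary 2.3], there are unitaries z_n ∈ ℒ₁ with ‖E_𝒟(y z_n y′)‖₂ → 0 for all y, y′ ∈ ℒ. Approximating p′ in ‖·‖₂ by finite sums of elementary tensors gives ‖E_Q(p′z_nu_λ\*)‖₂ → 0 for every λ ∈ Λ. This contradicts (5.3).

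So (5.2) holds in both parts, and Theorem C is proved. ∎
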